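\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\bV}{\mathbb V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Hm}{\mathcal H_{\rm mon}}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\gr}{\mathrm{Gr}}
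\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Gamma structures and Stokes phenomenon in FJRW theory]{Gamma structures and Stokes phenomenon for admissible Landau--Ginzburg pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be any nondegenerate quasi-homogeneous polynomial and $G$ any admissible group of diagonal symmetries. We study the quantum connection of the Fan--Jarvis--Ruan--Witten theory of $(W,G)$ on the whole state space, along all narrow directions. We prove that its Stokes decomposition is spanned by Gamma classes of topological $K$-theory classes, and that its Stokes matrices are integral.

Along these directions, this is the Landau--Ginzburg form of the compatibility of Gamma and Stokes structures conjectured by Katzarkov, Kontsevich and Pantev, and the rational $K$-theoretic part of Gamma conjecture II. We do not assume invertibility, concavity or semisimplicity, and the index may have any sign.
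\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{FJRW theory and its quantum connection}

\subsubsection{Admissible pairs and their states}
Let $W=\sum_{a\in A}c_ax^a$, with all $c_a\neq0$, be a nondegenerate quasi-homogeneous polynomial on $\C^N$. Its weights $q=(q_1,\dots,q_N)$ are normalized by $\la a,q\ra=1$ for $a\in A$. Let $G$ be a group of diagonal symmetries of $W$ containing $J=e^{2\pi\ii q}$. For a vector $\theta$ we write $|\theta|=\sum_j\theta_j$.

For $\Lambda\subset\{1,\dots,N\}$, let $V_\Lambda\subset\C^N$ be the coordinate subspace and $V_\Lambda^+=V_\Lambda\cap\{\Rea W>0\}$. Write $g\in G$ as $e^{2\pi\ii\theta(g)}$ with $\theta(g)\in[0,1)^N$, and set
$$I_g=\{j\mid\theta_j(g)=0\},\qquad N_g=\#I_g,\qquad \iota(g)=|\theta(g)-q|.$$
The state space of Fan--Jarvis--Ruan--Witten (FJRW) theory \cite{FJR} is
$$\cH=\bigoplus_{g\in G}\cH_g,\qquad \cH_g=H^*(V_{I_g},V_{I_g}^+;\C)^G .$$
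The sector $\cH_g$ sits in cohomological degree $N_g$. It is \emph{narrow} if $N_g=0$ and \emph{broad} otherwise. Its \emph{complex degree} is $N_g/2+\iota(g)$.

\begin{definition}
If $\Lambda\subset I_g$ and $W|_{V_\Lambda}=0$, then $V_\Lambda$ has a class in $\cH_g$. The span $\Hm\subset\cH$ of all such classes is the space of \emph{monomial states}.
\end{definition}

Every narrow state is monomial. If $W$ is invertible and $G$ is maximal, then $\Hm=\cH$; see Remark~\ref{rem:invertible}.

\subsubsection{Flat sections}
We use the cohomological field theory of Kiem and Li \cite{KL}. On narrow sectors it agrees with those of \cite{FJR} and \cite{PV}, by \cite{CLL}. It gives a pairing $\la\cdot,\cdot\ra$, a unit $\one\in\cH_J$, and a quantum connection
$$\nabla_{\partial/\partial t_i}=\frac{\partial}{\partial t_i}+\frac1z\phi_i\star_\bt,\qquad
\nabla_{z\partial/\partial z}=z\frac{\partial}{\partial z}-\frac1z\mathscr E(\bt)\star_\bt+\gr .$$
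Here $\bt=\sum t_i\phi_i$, $\mathscr E$ is the Euler vector field, and $\gr$ acts on $\cH_g$ by $\mu(g)=\frac{N_g-N}2+|\theta(g)|$. The genus-zero descendant invariants define an operator $S(\bt,z)=\mathrm{id}+O(z^{-1})$ such that $S(\bt,z)z^{-\gr}$ is a fundamental solution and
\begin{equation}\label{eq:unitary}
\la S(\bt,-z)\beta,S(\bt,z)\beta'\ra=\la\beta,\beta'\ra;
\end{equation}
see \cite{CIR} and \cite[Section 3.1]{SZ}.

\subsection{Gamma structures}
An automorphism $\varsigma$ of the field $\C$ acts on cohomology through the coefficients, and on $G$ entrywise. We put
$$\cH_\Q=\{\beta\in\cH\mid \varsigma(\beta_g)=\beta_{\varsigma(g)}\text{ for all $\varsigma$ and $g$}\}.$$
This $\Q$-form of $\cH$ is the image of $K_G^*(\C^N,\{\Rea W>0\})\otimes\Q$ under the equivariant Chern character \cite{AS}. Following Chiodo--Iritani--Ruan \cite{CIR} and Shen--Zhang \cite{SZ}, we define the \emph{Gamma map}
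\begin{equation}\label{eq:gamma}
\widehat\Gamma=\bigoplus_{g\in G}e^{-\pi\ii\,\iota(g)}\,(2\pi\ii)^{N_g/2}\prod_{j=1}^N\Gamma(1-\theta_j(g))\cdot\mathrm{Id}_{\cH_g}.
\end{equation}
On the narrow subspace it is a constant multiple of the map in \cite{SZ}. To $\beta\in\cH$ we attach the flat section
$$\Phi_\beta(\bt,z)=S(\bt,z)z^{-\gr}\widehat\Gamma\beta .$$

\subsection{Main results}

\subsubsection{Asymptotic classes}
Fix a point $\bt$ at which the connection converges. The \emph{quantum spectrum} $\mathfrak E(\bt)$ is the set of eigenvalues of $\mathscr E(\bt)\star_\bt$. The connection has \emph{exponential type} if, formally at $z=0$, it is a direct sum of regular singular connections twisted by $e^{-u/z}$, $u\in\mathfrak E(\bt)$.

A phase $\phi\in\R$ is \emph{admissible} if $e^{\ii\phi}$ is not parallel to a difference of two distinct eigenvalues. For such $\phi$, define
$$\cA_\phi(u)=\Big\{\beta\in\cH\ \Big|\ e^{u/z}\Phi_\beta\text{ has moderate growth as }z\to0,\ |\arg z-\phi|\le\frac\pi2\Big\}.$$
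For a connection of exponential type we have the \emph{Stokes decomposition} $\cH=\bigoplus_u\cA_\phi(u)$. The Stokes matrices compare the decompositions for $\phi$ and $\phi\pm\pi$.

\subsubsection{The Gamma conjecture for admissible pairs}
In quantum cohomology, the Stokes decomposition is expected to come from a semiorthogonal decomposition of the derived category \cite{Dub,GGI,SS}. In particular it should be defined over the rational structure given by the Gamma class \cite{KKP,Iri09}. Our main theorem establishes the latter property for every Landau--Ginzburg (LG) pair.

\begin{theorem}\label{thm:main}
Let $(W,G)$ be an admissible LG pair. There is an open set $\mathcal U\subset\Hm$, containing the span of the monomial states of complex degree $<1$, over which the quantum connection on $\cH$ converges. For every $\bt\in\mathcal U$:
\begin{enumerate}
\item The connection has exponential type and quasi-unipotent formal monodromy.
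\item For every admissible $\phi$ and every $u\in\mathfrak E(\bt)$, the space $\cA_\phi(u)$ is spanned by elements of $\cH_\Q$.
\item There is a lattice $\cH_\Z\subset\cH_\Q$ of full rank such that $\cH_\Z=\bigoplus_u\big(\cH_\Z\cap\cA_\phi(u)\big)$ for every admissible $\phi$. Hence all Stokes matrices are integral in bases of Gamma classes.
\end{enumerate}
\end{theorem}

When all the summands are lines, the theorem reads as follows.

\begin{corollary}
Suppose $\mathscr E(\bt)\star_\bt$ has simple spectrum at some $\bt\in\mathcal U$. Then each vector of the asymptotic basis of \cite{GGI} is proportional to the Gamma class of a topological $K$-class, and Dubrovin's Stokes matrix is conjugate to an integer matrix by a diagonal matrix.
\end{corollary}

\subsubsection{Quantum spectrum}
The proof also locates the eigenvalues. Let $e_1,\dots,e_N$ be the standard basis of $\Z^N$, and define
\begin{gather*}
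\bL=\{\theta\in\Q^N\mid e^{2\pi\ii\theta}\in G\},\qquad
\Sigma=\{\theta\in\R^N\mid\la a,\theta\ra\ge0\text{ for all }a\in A\},\\
Y=\Spec\C[\Sigma\cap\bL].
\end{gather*}

\begin{theorem}\label{thm:spectrum}
Let $h=\dim\Hm$. There are $\lambda_1,\dots,\lambda_h\in\Sigma\cap\bL$ and a biholomorphism of germs $\tau:(\C^h,0)\to(\Hm,0)$ such that every element of $\mathfrak E(\tau(t))$ is a critical value of
\begin{equation}\label{eq:f}
f_t=\sum_{j=1}^Ny^{e_j}+\sum_{i=1}^ht_iy^{\lambda_i}
\end{equation}
on some torus orbit of $Y$.
\end{theorem}

\begin{remark}[Earlier work]
\begin{enumerate}
\item Shen and Zhang \cite{SZ} consider pairs $(W,\la J\ra)$ of general type along one narrow curve, which lies in $\mathcal U$. They identify the asymptotic classes of the largest eigenvalues with Gamma classes for Fermat and mirror simple singularities, and leave the general Stokes matrices open. Their paper is our starting point.
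\item Gamma structures have been matched with Betti structures of mirrors for toric orbifolds \cite{Iri09}, for the narrow part of Gorenstein Calabi--Yau pairs \cite{CIR}, for simple singularities \cite{MZ}, and for chain polynomials with maximal group \cite{OT}. We follow the same general strategy. The pair $(Y,f_t)$ is the dual suggested by the constructions of Clarke \cite{Cla} and Borisov \cite{Bor}.
\item Mirror formulas in FJRW theory appear in \cite{CIR,Aco,RR,Gue}; see also \cite{Sho}. Our wall-crossing argument adapts the master space method of Zhou \cite{Zhou}. The use of Gevrey series to prove convergence is due to Iritani \cite{Iri07}.
\end{enumerate}
\end{remark}

\begin{remark}[Scope]
We do not construct semiorthogonal decompositions of the category of matrix factorizations. The lattice $\cH_\Z$ is only shown to be commensurable with the image of integral $K$-theory. Broad states outside $\Hm$ are included among the flat sections, but not among the parameters $\bt$.
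\end{remark}

\subsection{Plan of the paper}
In Section~\ref{sec:virtual} we show that $\cH$ is spanned by states attached to faces of the Newton polytope of $W$, and we define virtual classes in which the markings carrying such states may collide. In Section~\ref{sec:mirror} we deduce a convergent mirror formula on all of $\cH$. In Section~\ref{sec:cycles} we show that each $\beta\in\cH_\Q$ gives rational cycles on the orbit closures of $Y$. In Section~\ref{sec:stokes} we compare the flat sections with integrals over these cycles and prove the theorems.

\section{Virtual classes for labelled curves}\label{sec:virtual}

\subsection{Faces of the Newton polytope}

\begin{lemma}\label{lem:positive}
We have $|\lambda|\ge0$ for all $\lambda\in\Sigma$.
\end{lemma}
\begin{proof}
Fix $b\ge0$ and let $\Lambda=\{j\mid\lambda_j<-b\}$. Then $W|_{V_\Lambda}=0$. Since the singularity is isolated, at least $\#\Lambda$ of the derivatives $\partial_kW$ are nonzero on $V_\Lambda$. For each such $k$, some monomial of $W$ is $x_k$ times a nonconstant monomial on $V_\Lambda$, so $\lambda_k>b$. Thus $\#\{j\mid\lambda_j>b\}\ge\#\{j\mid\lambda_j<-b\}$. Now integrate over $b$.
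\end{proof}

Let $A_\Lambda$ be the set of $a\in A$ supported in $\Lambda$. A \emph{coordinate face} is a set of the form $F=A_\Lambda$, possibly empty. Given $F$, let $U$ be the set of indices of the variables occurring in $F$, let $d$ be the rank of $F$, and let $n=N-d$. The dual face $\Sigma_F=\Sigma\cap F^\perp$ has dimension $n$, and contains $e_j$ exactly when $j\notin U$. The lattice points in its relative interior form the set
$$\Theta_F=\{\theta\in\bL\mid\la a,\theta\ra=0\text{ for }a\in F,\ \la a,\theta\ra>0\text{ for }a\in A\setminus F\}.$$
If $\Lambda\subset I_g$, let $\theta(g,\Lambda)$ be obtained from $\theta(g)$ by changing the entries in $I_g\setminus\Lambda$ from $0$ to $1$. It lies in $\Theta_{A_\Lambda}$.

The dual lattice $\bL^\vee\subset\Z^N$ consists of the exponents of $G$-invariant Laurent monomials. Put $X_F=\Spec\C[\bL^\vee\cap\R_{\ge0}F]$, with dense torus $\jmath:T_F\to X_F$ and boundary $\partial X_F$. The function $W_F=\sum_{a\in F}c_ax^a$ is defined on $X_F$. Whenever $A_\Lambda=F$, there is a natural map $r:V_\Lambda\to X_F$ with $r^*W_F=W$.

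\begin{definition}
A \emph{face datum} is a coordinate face $F$ together with a class
$$\alpha\in H^d(X_F,\{\Rea W_F>0\};\jmath_!\Q)=H^d(X_F,\partial X_F\cup W_F^{-1}(1);\Q).$$
The datum $(\emptyset,1)$ is called \emph{trivial}. For $\Lambda\subset I_g$ with $A_\Lambda=F$, we write $\xi_{g,\Lambda}\in\cH_g$ for the Gysin image of $r^*\alpha\in H^d(V_\Lambda,V_\Lambda^+)$.
\end{definition}

The trivial datum gives the monomial states. For degree reasons,
\begin{equation}\label{eq:degree}
\xi_{g,\Lambda}=0\quad\text{unless}\quad 2\,\#\Lambda=N_g+d .
\end{equation}

\subsection{An Euler class}

\subsubsection{Labelled curves}
A \emph{labelled curve} is a projective family $\pi:\mathcal C\to\mathcal B$ of genus-zero nodal curves, with sections $p_i$ in the smooth locus and labels $\theta_i\in\Sigma\cap\bL$. Sections whose labels lie on $\partial\Sigma$ must be pairwise disjoint. All other collisions are allowed.

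A \emph{spin structure} consists of a balanced orbifold structure at the nodes, a representable tuple of line bundles $L_1,\dots,L_N$, and isomorphisms
\begin{equation}\label{eq:spin}
\bigotimes_jL_j^{m_j}\cong\omega_\pi^{\la m,q\ra}\Big(-\sum_i\la m,\theta_i-q\ra p_i\Big),\qquad m\in\bL^\vee,
\end{equation}
multiplicative in $m$. For disjoint markings with labels $\theta(g_i)$ this is the usual notion, with the orbifold structure at the markings forgotten.

Spin structures exist exactly when $2q+\sum_i(\theta_i-q)\in\Z^N$; otherwise all classes below are zero by convention. In genus zero, the stack of spin structures is then proper over $\mathcal B$, and each fibre is a single point with finite stabilizer. It therefore has the rational cohomology of $\mathcal B$, and we do not distinguish the two. A $\C^*$-action on the family lifts to it after a finite cover of $\C^*$.

Put $\cL=\bigoplus_jL_j$. For a section $x$ of $\cL$ on a fibre, \eqref{eq:spin} makes $W(x)$ a one-form with at most simple poles, located at the points with labels on $\partial\Sigma$. Choose a set $R$ of pairs $(i,j)$ with two properties: the points $p_i$ occurring in $R$ are pairwise disjoint, and $(i,j)\in R$ whenever $x_j$ occurs in a monomial $a\in A$ with $\la a,\theta_i\ra=0$. Set
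$$\cR_i=\bigoplus_{j:(i,j)\in R}L_j|_{p_i},\qquad\cR=\bigoplus_i\cR_i,\qquad\cL_0=\ker(\cL\to\cR).$$
The residue of $W(x)$ at $p_i$ is a function $w_i$ on $\cR_i$ if $\theta_i\in\partial\Sigma$. For the other points put $w_i=0$. Let $w=\sum_iw_i$. Note that $dW(x)$ is a section of $\cL_0^\vee\otimes\omega$.

An \emph{insertion} at $p_i$ is a class in $H^*(\cR_i,\{\Rea w_i>0\})$. We use two kinds.
\begin{itemize}
\item[(a)] The point is disjoint from all others and has label $\theta(g,\Lambda)$. Then any $G$-invariant class in $H^*(V_\Lambda,V_\Lambda^+)$ is an insertion. For $\Lambda=I_g$ these are the states in $\cH_g$.
\item[(b)] The point has a face datum $(F,\alpha)$ and a label in $\Theta_F$. For $m\in\bL^\vee\cap\R_{\ge0}F$, the right side of \eqref{eq:spin} maps to $\omega(p_i)^{\la m,q\ra}$ near $p_i$. Indeed, when $F\ne\emptyset$ any point meeting $p_i$ has a label $\theta'$ with $\theta'-q\in\Sigma$. Taking residues gives a map $r:\cR_i\to X_F$ with $r^*W_F=w_i$, and the insertion is $r^*\alpha$.
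\end{itemize}

\subsubsection{Models}
A \emph{model} consists of a complex of vector bundles $s:E^0\to E^1$ representing $R\pi_*\cL$, a surjection $E^0\to\cR$ representing evaluation, and a continuous fibrewise map $\sigma:E^0\to(E^1)^\vee$. Fibrewise, $H^1(\cL_0)$ is then a quotient of $E^1$. We require:
\begin{itemize}
\item[(M1)] $\sigma(x)(s(x))=w(x)$ for all $x\in E^0$;
\item[(M2)] if $s(x)=0$, then $-\sigma(x)$ is the residue pairing of $H^1(\cL_0)$ with $dW(x)$.
\end{itemize}
Choose a Hermitian metric on $E^1$, and let $\sigma^\dagger(x)\in E^1$ be dual to $\sigma(x)$. On the zero locus of $s-\sigma^\dagger$ we have $w=\|\sigma\|^2$. If also $\Rea w\le0$, then $s(x)=0$ and $dW(x)=0$, so $x=0$ by nondegeneracy. The product of the insertions is supported in $\{\Rea w\le0\}$. Hence
$$e(E^1,s-\sigma^\dagger)\cup\prod_i(\text{insertion at }p_i)\in H^*(E^0,E^0\setminus\mathcal B).$$
Its image in $H^*(\mathcal B)$ under the Thom isomorphism is the \emph{virtual class}, denoted by $\mathbf c$.

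\begin{lemma}\label{lem:model}
Models exist, and $\mathbf c$ is independent of all choices. It commutes with base change and has an equivariant lift for $\C^*$-equivariant families.
\end{lemma}
\begin{proof}
The existence of $E^0\to E^1$ and $E^0\to\cR$ is standard; see \cite[Section 4]{PV}. Two choices become isomorphic, as complexes of topological bundles over $\cR$, after adding complexes $K\xrightarrow{=}K$. Adding such a complex changes neither $\mathbf c$ nor the existence of $\sigma$.

Conditions (M1) and (M2) are affine in $\sigma$. So any two choices are homotopic, and local choices on $\mathcal B$ can be glued by a partition of unity and averaged over $S^1$. Locally, take a sufficiently ample divisor $Q$ away from the special points, and let $E^0=\pi_*\cL(Q)$ and $E^1=\pi_*(\cL(Q)|_Q)$. In local coordinates along $Q$, split $x=x_++x_-$ into regular and polar parts, and identify $E^1$ with the space of polar parts. Then
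$$\sigma(x)(e)=-\operatorname{Res}_Q\int_0^1dW(x_++vx_-)(e)\,dv$$
satisfies (M2), and it satisfies (M1) by the residue theorem.

Finally, a model for a larger set $R$ is also a model for a smaller one, and models pull back.
\end{proof}

\begin{lemma}\label{lem:KL}
\begin{enumerate}
\item On $\overline{\mathcal M}_{0,k}$, with states in $\cH_{g_i}$ inserted, the Kiem--Li class is $(-1)^D\mathbf c$, where $D=\sum_i\iota(g_i)-N+2|q|$.
\item An insertion of kind {\rm(a)} may be replaced by its Gysin image in $\cH_g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Kiem and Li represent a state by a Borel--Moore class on $V_{I_g}\cap W^{-1}(0)$, that is, by a class in $H^*(V_{I_g},\{W\ne0\})$. This maps to our $\cH_g$. They use an algebraic model, and the insertions give a Borel--Moore class $\xi$ on $\{w=0\}\subset E^0$. Their class is $(-1)^Ds^!_\sigma(\xi)$, with $D=-\chi(\cL)$. We must check that $s^!_\sigma(\xi)=\xi\cap e(E^1,s-\sigma^\dagger)$.

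In \cite[Section 3.1]{KL}, $\xi$ is written as the sum of a class on $\{\sigma=0\}$ and a class pushed forward from the normalized blowup of this locus. On $\{\sigma=0\}$, both operations are the cap product with $e(E^1,s)$. On the blowup, $\sigma$ maps $E^1$ onto $\mathcal O(-\mathfrak Z)$, where $\mathfrak Z$ is the exceptional divisor. The kernel $E'$ contains $s$. Under the orthogonal splitting $E^1=E'\oplus\mathcal O(-\mathfrak Z)$, the section $\sigma^\dagger$ is the conjugate of the canonical section $1_{\mathfrak Z}$ of $\mathcal O(\mathfrak Z)$. Thus
$$e(E^1,s-\sigma^\dagger)=-e(E',s)\,e(\mathcal O(\mathfrak Z),1_{\mathfrak Z}),$$
which is the expression defining $s^!_\sigma$. (For narrow sectors compare \cite{CLL}.)

(2) Take a model for the label $\theta(g)$. The preimage of $V_\Lambda$ in $E^0$ gives a model for $\theta(g,\Lambda)$, with the same $E^1$ and $\cL_0$. Apply the projection formula.
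\end{proof}

\subsubsection{Two reductions}
Multiplication by $e^{\pi\ii\,\iota(g)}$ on $\cH_g$ identifies the genus-zero theory of $(-1)^D\mathbf c$ with that of $\mathbf c$, up to a constant factor in the pairing. It preserves $\one$ and $\Hm$. \emph{From now on we use the classes $\mathbf c$, and accordingly omit the factor $e^{-\pi\ii\,\iota(g)}$ from \eqref{eq:gamma}.}

The pairing of $\cH_g$ with $\cH_{g^{-1}}$ is the three-point class with $\one$. There $L_j=\mathcal O$ for $j\in I_g$, and $L_j=\mathcal O(-1)$ otherwise. So the pairing is defined over $\Q$ and depends only on $I_g$.

The coefficients $(c_a)\in(\C^*)^A$ for which $W$ is nondegenerate form a connected Zariski open set. Over this set, the spaces $\cH$, $\cH_\Q$, $\Hm$ and the classes $\mathbf c$ are locally constant. \emph{We may therefore assume that the $c_a$ are general.}

\subsection{Generators of the state space}

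\begin{proposition}\label{prop:span}
The states $\xi_{g,\Lambda}$, for all face data, span $\cH$.
\end{proposition}
\begin{proof}
By quasi-homogeneity we may replace $\{\Rea W>0\}$ by $W^{-1}(1)$. All groups then carry mixed Hodge structures. The sector $\cH_g$ is pure of weight $N_g$: for $N_g>0$ it is a summand of the Tate-twisted primitive cohomology of a quasi-smooth hypersurface.

We use the following theorem of Batyrev and Stienstra \cite{Bat,Sti}. For general coefficients, $H^k(T_F,W_F^{-1}(1))$ vanishes if $k\ne d$. For $k=d$ it has weights $\ge d$, and its weight $d$ part is spanned by the forms $x^m\,dx/x$ with $m$ interior to $\R_{\ge0}F$. These top-degree forms are holomorphic on a toric resolution of $X_F$, so they define classes relative to $\partial X_F$. Thus the weight $d$ part is spanned by restrictions of face data.

Let $T_\Lambda$ be the dense torus of $V_\Lambda$, and let $F=A_\Lambda$. The quotient $T_\Lambda/G$ is the product of $T_F$ and a torus. By the K\"unneth formula, the part of weight $\le k$ in $H^k(T_\Lambda,W^{-1}(1))^G$ is spanned by restrictions of classes $r^*\alpha$.

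Exhaust $V_{I_g}$ by open sets $\emptyset=O_0\subset O_1\subset\cdots$, adding one orbit $T_\Lambda$ at a time. Suppose $\beta\in\cH_g$ vanishes on $O_{i-1}$. Then $\beta|_{O_i}$ is the Gysin image of a class in some $H^k(T_\Lambda,W^{-1}(1))^G$. By purity and strictness, this class can be chosen of weight $\le k$. After subtracting a combination of states $\xi_{g,\Lambda}$, the class $\beta$ therefore vanishes on $O_i$. The result follows by induction.
\end{proof}

\begin{remark}\label{rem:invertible}
If $W$ is invertible and $G$ is maximal, then $X_F=\C^d$ and $W_F$ is linear. The group $H^d(T_F,W_F^{-1}(1))$ then has weight $2d$. So only the trivial datum is needed, and $\cH=\Hm$.
\end{remark}

\subsection{Rational tails}
Fix a face datum and let $\theta\in\Theta_F+(\Sigma\cap\bL)$. If $\theta_j\ne0$ for some $j\in U$, set $[\theta](z)=0$. Otherwise put $g=e^{2\pi\ii\theta}$ and $\Lambda=\{j\mid\theta_j\in\Z_{\le0}\}$. Then $A_\Lambda=F$, and we set
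\begin{equation}\label{eq:bracket}
[\theta](z)=\prod_{j=1}^N\frac{\prod_{0<b<\theta_j}bz}{\prod_{\theta_j\le b<0}bz}\cdot\xi_{g,\Lambda},
\end{equation}
where $b$ runs over $\theta_j+\Z$. The face datum is suppressed from the notation. For $\theta\in\Theta_F$ we have
\begin{equation}\label{eq:relations}
[\theta+e_j]=\theta_jz\,[\theta]\quad(j\notin U),\qquad\theta_j[\theta]=0\quad(j\in U).
\end{equation}
Only the case $j\notin U$, $\theta_j=0$ needs comment. There $W|_{V_\Lambda}$ is independent of $x_j$, so the Gysin map from $V_{\Lambda\setminus\{j\}}$ to $V_\Lambda$ is zero.

The power of $z$ in \eqref{eq:bracket} is $|\theta|-|\theta(g,\Lambda)|$. If $\xi_{g,\Lambda}\ne0$, then $\mu(g)=|\theta(g,\Lambda)|-n/2$ by \eqref{eq:degree}. Hence
\begin{equation}\label{eq:homog}
z^{\gr}[\theta](z)=z^{|\theta|-n/2}\,[\theta](1).
\end{equation}

Let $B$ be a set of points with insertions of kind (b), at most one of which has a nontrivial face datum. We give $B$ that datum (the trivial one if there is none), and the label
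$$\theta_B=q+\sum_{i\in B}(\theta_i-q).$$

\begin{lemma}\label{lem:tail}
Let $\C^*$ act on a labelled curve, trivially on the base. Suppose the curve is the union of a curve $\mathcal C'$ with trivial action and a rational tail with nontrivial action. Suppose the markings on the tail are those of $B$, and all lie at the fixed point other than the node. Let $z$ be the equivariant cotangent class at that point.

Then $\mathbf c$ is the virtual class of $\mathcal C'$ with $[\theta_B](z)$ inserted at the node. If $\mathcal C'$ is replaced by a single marking with a state $\beta$, then $\mathbf c=\la\beta,[\theta_B](z)\ra$.
\end{lemma}
\begin{proof}
Take an equivariant model and restrict to the fixed part of $E^0$. There $s-\sigma^\dagger$ takes values in the fixed part of $E^1$. So $\mathbf c$ is the class defined by the fixed parts, multiplied by $e(E^{1,\rm mov})/e(E^{0,\rm mov})$.

Write $\theta=\theta_B$, and let $\zeta$ be a linear coordinate on the tail vanishing at the markings. Away from $0$ and $\infty$, the sections of $L_j$ on the tail are spanned by $\zeta^b(d\zeta/\zeta)^{q_j}$ with $b\in\theta_j+\Z$. Such a section spans a line with Chern class $bz$. It is regular at $0$ if $b\ge\theta_j$, and at $\infty$ if $b\le0$. Thus the moving part of $H^0$ is indexed by $\theta_j\le b<0$, and that of $H^1$ by $0<b<\theta_j$. This gives the product in \eqref{eq:bracket}.

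If $\theta_j\ne0$ for some $j\in U$, then the fibre of $L_j$ at $0$ is moving. So $r$ maps the fixed part into $\partial X_F$, and the insertion restricts to zero.

Otherwise, note that $L_j$ has a nonzero invariant section on the tail exactly when $j\in\Lambda$. For $j\in I_g\setminus\Lambda$, invariant sections on the whole curve must vanish at the node. Hence the fixed part is a model for $\mathcal C'$ with label $\theta(g,\Lambda)$ and insertion $r^*\alpha$ at the node. Now apply Lemma~\ref{lem:KL}(2).

In the last case of the lemma, the fixed part is a model for a line with two markings, carrying $\beta$ and $r^*\alpha$. Adding a third marking with label $q$ does not change $\cL$. So this model computes $\la\beta,\xi_{g,\Lambda},\one\ra_{0,3}=\la\beta,\xi_{g,\Lambda}\ra$.
\end{proof}

Equivariant classes of a point are polynomials. So the last assertion shows that $[\theta](z)\in\cH[z]$.

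\section{A mirror formula via wall-crossing}\label{sec:mirror}

\subsection{Wall-crossing}
Consider points $1,\dots,\ell$ with insertions of kind (b), at most one of them nontrivial. We call these points \emph{active}. For a nonempty set $B$ of active points, put
$$\mathsf m_B(z)=(-z)^{1-\#B}\,[\theta_B](z),$$
and let $\mathsf m_B^+(z)$ be its polynomial part.

\begin{proposition}\label{prop:wall}
For $\beta\in\cH$ and $k\ge0$, the coefficient of $(-z)^{-k-1}$ in $\la\beta,\mathsf m_{\{1,\dots,\ell\}}(z)\ra$ equals
$$\sum\big\la\beta\psi^k,\mathsf m^+_{B_1}(\psi),\dots,\mathsf m^+_{B_p}(\psi)\big\ra_{0,p+1},$$
where the sum is over the partitions of $\{1,\dots,\ell\}$ into $p\ge2$ blocks.
\end{proposition}
\begin{proof}
For $\ell=1$ both sides vanish. We first consider a more general integral. Take at least one \emph{heavy} point of weight $1$, each with an insertion in $\cH[\psi]$. Give the active points generic weights $\mathbf w$ in $(0,1)$, so that the total weight of all points exceeds $2$. Let $\mathcal I(\mathbf w)$ be the integral of $\mathbf c$, with the $\psi$-classes, over Hassett's smooth projective space of weighted stable curves \cite{Has}. We claim that
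\begin{equation}\label{eq:claim}
\mathcal I(\mathbf w)=\sum\big\la\text{heavy insertions},\mathsf m^+_{B_1}(\psi),\dots,\mathsf m^+_{B_p}(\psi)\big\ra_0,
\end{equation}
summed over the partitions of the active points into blocks of weight less than $1$.

Increase the weights across a single wall $\sum_{i\in B}\mathbf w_i=1$, from $\mathbf w^-$ to $\mathbf w^+$. Let $M$ be the space for $\mathbf w^-$, and $Z\subset M$ the locus where the points of $B$ coincide. Then $Z$ is the Hassett space in which $B$ is replaced by one heavy point. Let $\psi$ be the cotangent class at this point. The normal bundle of $Z$ is the sum of $\#B-1$ copies of the tangent line.

Let $\widetilde M$ be the blowup of $M\times\bP^1$ along $Z\times0$. Let $\C^*$ act on $\bP^1$ with tangent weight $v$ at $0$. Pull the universal curve back to $\widetilde M$, and blow up the common section $p_i$, $i\in B$, over the exceptional divisor. The sections lift, and we obtain an equivariant labelled curve over $\widetilde M$. The $\psi$-classes at the heavy points are unchanged. There are three fixed loci.
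\begin{itemize}
\item The locus $M\times\infty$ has normal weight $-v$ and carries the family for $\mathbf w^-$.
\item The strict transform of $M\times0$ has normal weight $v$. Its family is stable for $\mathbf w^+$, and defines a birational map to the space for $\mathbf w^+$.
\item The remaining locus is a copy of $Z$, over which the curve is as in Lemma~\ref{lem:tail}. If $\epsilon$ is the coordinate on $\bP^1$ and $\zeta$ is a coordinate at the common section, then the tail has coordinate $\zeta/\epsilon$. So $z=\psi+v$, and the normal bundle has Euler class $v(-z)^{\#B-1}$.
\end{itemize}
The equivariant integral over $\widetilde M$ is a polynomial in $v$. We take the coefficient of $v^{-1}$ in the localization formula. The third locus contributes the insertion $v^{-1}\mathsf m_B(\psi+v)$, whose coefficient of $v^{-1}$ is $\mathsf m_B^+(\psi)$. Therefore
$$\mathcal I(\mathbf w^-)=\mathcal I(\mathbf w^+)+\mathcal I_Z,$$
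where $\mathcal I_Z$ is the integral over $Z$ with the new heavy insertion $\mathsf m_B^+(\psi)$.

Once no two points may collide, apply the same construction to a singleton $B$. Then $Z=M$ and the second locus is empty. So the active point can be replaced by a heavy point with insertion $\mathsf m_B^+(\psi)$. This proves \eqref{eq:claim}, by induction on the number of active points and then on the number of subsets of weight less than $1$.

Finally, take one heavy point with insertion $\beta\psi^k$, and active weights slightly larger than $1/\ell$. All proper subsets then have weight less than $1$, and the moduli space is $\bP^{\ell-2}$. Its family is induced by the equivariant family of configurations $(\infty,0,p_2,\dots,p_\ell)$ over $\C^{\ell-1}$. Restricting to the origin and using Lemma~\ref{lem:tail}, we get $\mathbf c=\la\beta,[\theta_{\{1,\dots,\ell\}}](z)\ra$. On $\bP^{\ell-2}$, both $-z$ and the $\psi$-class at the heavy point are the hyperplane class. So $\mathcal I(\mathbf w)$ is the stated coefficient.
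\end{proof}

\subsection{The $I$-functions}
By Proposition~\ref{prop:span}, we can choose a basis of $\cH$ consisting of states $\xi_{g,\Lambda}=[\theta(g,\Lambda)]$. We arrange that the first $h$ of them have trivial face datum and form a basis of $\Hm$. Write their labels as $q+\lambda_1,\dots,q+\lambda_h$, so that $\lambda_i\in\Sigma\cap\bL$. From now on we use only the finitely many face data that occur in this basis.

For each of these data and each $\theta\in\Theta_F$, define
\begin{equation}\label{eq:I}
I_\theta(t,z)=\sum_{m\in\Z_{\ge0}^h}\frac{t^m}{m!\,(-z)^{|m|}}\,[\theta+m\lambda](z),\qquad m\lambda=\sum_im_i\lambda_i .
\end{equation}
Only the $\lambda_i$ in $\Sigma_F$ contribute. We have $-z\partial_{t_i}I_\theta=I_{\theta+\lambda_i}$, where the right side is zero if $\lambda_i\notin\Sigma_F$. Let $\mathsf I(t,z)$ be the operator which sends each basis vector $[\theta]$ to $I_\theta$. Then $\mathsf I(0,z)=\mathrm{id}$.

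\begin{proposition}\label{prop:mirror}
There is a formal series $\tau(t)=\sum_it_i[q+\lambda_i]+O(t^2)$ with values in $\Hm$ such that
$$P_\theta(t,z):=S(\tau(t),-z)\,I_\theta(t,z)\in\cH[z][[t]]$$
for each face datum and each $\theta\in\Theta_F$.
\end{proposition}
\begin{proof}
Let $I_q$ be the series for the trivial datum and the label $q$. Let $\varepsilon$ be a square-zero parameter with the parity of $\alpha$. Sum Proposition~\ref{prop:wall} over all choices of active points, with weight $1/\ell!$, with a factor $t_i$ for each label $q+\lambda_i$, and with a factor $\varepsilon$ for the label $\theta$. The result says that $-zI_q+\varepsilon I_\theta$ lies on Givental's Lagrangian cone. So all the $I_\theta$ are tangent to the cone at the point $-zI_q$.

By \cite{Giv} and \cite[Appendix B]{CCIT}, this tangent space is $S(\tau,-z)^{-1}\cH[z][[t]]$ for a unique $\tau$, which has the stated linear term. Thus $\mathsf I=S(\tau,-z)^{-1}\mathsf P$ is the Birkhoff factorization of $\mathsf I$, where $\mathsf P$ sends each basis vector $[\theta]$ to $P_\theta$. Since $\mathsf I$ preserves $\Hm$, so do both factors. Finally, $S(\tau,z)^{-1}\one=\one+\tau/z+\cdots$, so $\tau$ takes values in $\Hm$.
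\end{proof}

\subsection{Convergence}
For $\rho>0$, let $\mathscr G_\rho$ be the Banach algebra of series $\sum_{k\ge0}a_kz^k$ with finite norm $\sum_k|a_k|\rho^k/k!$. Below, $C$ denotes constants that are independent of the labels $\theta,\theta'$. The constants $C_\theta$ may depend on them.

\begin{proposition}\label{prop:convergence}
There are $\rho>0$ and a ball around $t=0$ on which every $P_\theta$ is holomorphic with values in $\cH\otimes\mathscr G_\rho$. On this ball, $\tau(t)$ and the operators $\partial_{t_i}\tau\star_{\tau(t)}$ are holomorphic, and
\begin{equation}\label{eq:Sbound}
\|S(\tau(t),z)^{\pm1}\|\le e^{C\|t\|/|z|}.
\end{equation}
\end{proposition}
\begin{proof}
Write $\theta=\theta^+-\theta^-$ in terms of its positive and negative parts. Up to factors exponential in $\|\theta\|$, the coefficient in \eqref{eq:bracket} has size $\Gamma(1+|\theta^+|)/\Gamma(1+|\theta^-|)$. By Lemma~\ref{lem:positive},
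$$\|[\theta](1)\|\le C^{1+\|\theta\|}\,\Gamma(1+|\theta|).$$

Consider $\mathsf G_{\theta\theta'}=\la I_\theta(t,-z),I_{\theta'}(t,z)\ra$, where the two face data may differ. By \eqref{eq:unitary} and Proposition~\ref{prop:mirror}, it contains no negative powers of $z$. The term indexed by $m',m''$ is a multiple of $t^mz^k$, where $m=m'+m''$ and
$$0\le|\theta+m'\lambda|+|\theta'+m''\lambda|-|m|-k\le2N .$$
In particular $k\le C|m|+C_\theta$. For $k\ge0$, its coefficient is bounded by
$$C_\theta C^{|m|}\frac{(k+|m|+2N)!}{|m|!}\le C_\theta C^{|m|}\,k!,$$
after enlarging the constants. So all $\mathsf G_{\theta\theta'}$ are holomorphic with values in $\mathscr G_1$ on a common ball.

Let $\mathsf G$ be the matrix of these functions for the basis labels. At $t=0$ it is the matrix of the pairing, so it is invertible on a smaller ball. Hence $\mathsf I^{-1}I_\theta=\mathsf G^{-1}\mathsf G_{\bullet\theta}$ is holomorphic there for all $\theta$, with values in $\cH\otimes\mathscr G_1$.

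Restrict to a line $t=\epsilon t^0$ with $\|t^0\|=1$. We have just shown that $\Omega=-z\,\mathsf I^{-1}\partial_\epsilon\mathsf I$ is holomorphic with entries in $\mathscr G_1$, with bounds uniform in $t^0$. The quantum differential equation gives
$$z\partial_\epsilon\mathsf P=(\partial_\epsilon\tau\star_\tau)\mathsf P-\mathsf P\Omega .$$
Denote values at $z=0$ by a subscript $0$. Then $\partial_\epsilon\tau\star_\tau=\mathsf P_0\Omega_0\mathsf P_0^{-1}$, and
$$\partial_\epsilon\mathsf P=z^{-1}\big(\mathsf P_0\Omega_0\mathsf P_0^{-1}\mathsf P-\mathsf P\Omega\big),\qquad\mathsf P|_{\epsilon=0}=\mathrm{id}.$$

For $\rho'<\rho$, the map $a\mapsto(a-a_0)/z$ from $\mathscr G_\rho$ to $\mathscr G_{\rho'}$ has norm at most $(\rho-\rho')^{-1}$. So near the identity, the right side is a holomorphic map from $\mathscr G_\rho$ to $\mathscr G_{\rho'}$, with bound and Lipschitz constant $C/(\rho-\rho')$. These are the hypotheses of the abstract Cauchy--Kowalevski theorem \cite{Nir,Nis}. It gives a bounded holomorphic solution with entries in $\mathscr G_{1/2}$, on a disc and with a bound independent of $t^0$.

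The formal solution is unique, so $\mathsf P$ converges. Then so do $P_\theta=\mathsf P\,\mathsf I^{-1}I_\theta$, the operators $\partial_{t_i}\tau\star_\tau$, and $\tau$ itself. Integrating $z\partial_\epsilon S=-(\partial_\epsilon\tau\star_\tau)S$ gives \eqref{eq:Sbound}.
\end{proof}

\section{Gamma classes and rapid decay cycles}\label{sec:cycles}

\subsection{Oscillatory integrals on toric varieties}
Fix a face datum. Let $Y_F=\Spec\C[\Sigma_F\cap\bL]$. It is an orbit closure in $Y$ of dimension $n$. Write $\jmath$ for the inclusion of its dense torus, $\partial Y_F$ for the boundary, and $dy/y$ for an integral generator of the invariant $n$-forms. The forms $y^\theta dy/y$, $\theta\in\Theta_F$, are holomorphic on a toric resolution. In particular they can be integrated over compact semialgebraic chains.

For a regular function $f$ on $Y_F$, put
\begin{equation}\label{eq:GM}
\mathcal G_F(f)=\C[\Theta_F][z^{\pm1}]\Big/\big(z\theta_jy^\theta-y^\theta\,y_j\partial_jf\big)_{\theta,j},
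\end{equation}
where we divide by the $\C[z^{\pm1}]$-span of the indicated elements, and $y_j\partial_jy^\lambda=\lambda_jy^\lambda$. The connection on it is given by $z^2\partial_z+f$.

This is the $n$-th de Rham cohomology of the pair $(Y_F,\partial Y_F)$, twisted by $e^{-f/z}$. Indeed, on a toric resolution with boundary $\partial$, that cohomology is computed by $\Omega^\bullet(\log\partial)(-\partial)$. Each term is a sum of copies of the canonical bundle, whose sections are $\C[\Theta_F]$ and whose higher cohomology vanishes.

Thus $\mathcal G_F(f)$ is the localized Laplace transform of a regular holonomic module of geometric origin. Its solutions are the integrals over \emph{rapid decay cycles}, which are dual to $H^n(Y_F,\{\Rea(f/z)\gg0\};\jmath_!\Q)$. We recall its Stokes structure from \cite[Chapter XII]{Mal} and \cite{Sab,DHMS}; see \cite{FJ} for the period pairing of a pair.

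Let $\Delta$ be an open disc of radius $c$ centered at $0$, whose boundary contains none of the finitely many singular points of $Rf_*\jmath_!\Z$. Let $\Omega_\phi=\{|\arg u-\phi|<\pi/4\}$, and set
$$\bV_\phi=\operatorname{Hom}\Big(H^n\big(f^{-1}(\Delta\cup\Omega_\phi),f^{-1}(\Omega_\phi\setminus\overline\Delta);\jmath_!\Z\big),\Z\Big).$$
These lattices form a local system over $\phi\in\R$.

\begin{proposition}[\cite{Mal,Sab,DHMS}]\label{prop:laplace}
The connection $\mathcal G_F(f)$ has exponential type and quasi-unipotent formal monodromy. For generic $\phi$ we have $\bV_\phi=\bigoplus_{u\in\Delta}\bV_\phi(u)$, where $\bV_\phi(u)$ is the lattice of thimbles leaving $u$ in the direction $\phi$.

Let $|\phi'-\phi|\le\pi/2$ and let $b<c/2$ be generic. The class of a compact relative cycle $\gamma$ in $\bV_{\phi'}\otimes\C\cong\bV_\phi\otimes\C$ lies in the sum of the $\bV_\phi(u)\otimes\C$ with $\Rea(e^{-\ii\phi'}u)>b$ if and only if
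$$\int_\gamma y^\theta e^{-f/z}\frac{dy}y=O(e^{-b/|z|})\qquad(z\to0,\ \arg z=\phi')$$
for all $\theta\in\Theta_F$.
\end{proposition}

This is usually stated for rapid decay cycles. To reduce to that case, extend $\gamma$ to infinity over $\{\Rea(e^{-\ii\phi'}u)>c/2\}$. This changes the integrals by $O(e^{-c/2|z|})$.

\subsection{Rationality at the origin}
The restriction of $f_0$ to $Y_F$ is $\sum_{j\notin U}y^{e_j}$. Let $H$ be the fibre of $\mathcal G_F(f_0)$ at $z=1$. By \eqref{eq:GM}, it is defined by the relations
\begin{equation}\label{eq:Brel}
y^{\theta+e_j}=\theta_jy^\theta\quad(j\notin U),\qquad\theta_jy^\theta=0\quad(j\in U).
\end{equation}
So $H$ is spanned by the classes
$$\eta_{g,\Lambda}=\frac{y^\theta}{(2\pi\ii)^{\#\Lambda-d}\prod_{j\notin\Lambda}\Gamma(\theta_j)},\qquad\theta=\theta(g,\Lambda),\quad\Lambda\subset I_g,\quad A_\Lambda=F .$$
Rapid decay cycles give $H$ a rational structure, and hence an action of $\operatorname{Aut}(\C)$.

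\begin{lemma}\label{lem:galois}
We have $\varsigma(\eta_{g,\Lambda})=\eta_{\varsigma(g),\Lambda}$ for all $\varsigma\in\operatorname{Aut}(\C)$.
\end{lemma}
\begin{proof}
Write $I=I_g=I_{\varsigma(g)}$. Let $Y'$ be the toric variety of the cone
$$\Sigma'=\Sigma_F\cap\{\theta_j\ge0\text{ for }j\in I\setminus\Lambda\},$$
and let $H'$ be the analogue of $H$ for $Y'$. The labels $\theta(g,\Lambda)$ and $\theta(\varsigma(g),\Lambda)$ are interior to $\Sigma'$. The map of pairs $(Y_F,\partial Y_F)\to(Y',\partial Y')$ induces a rational map $H'\to H$. So it suffices to prove the identity in $H'$.

The character group of $G$ acts on $Y'$ and preserves $f_0$. It splits $H'$ into eigenspaces $H'_g$, spanned by the $y^{\theta'}$ with $e^{2\pi\ii\theta'}=g$. We have $\varsigma(H'_g)=H'_{\varsigma(g)}$.

We claim that $\eta_{g,\Lambda}$ spans $H'_g$. If $y^{\theta'}\ne0$, then $\theta'$ vanishes on $U$. Also $\theta'_j\ge1$ for $j\in I\setminus\Lambda$. So we can raise $\theta'$ until $\theta'\ge\theta(g,\Lambda)$ entrywise, using \eqref{eq:Brel} with nonzero coefficients only. The resulting monomial is a multiple of $\eta_{g,\Lambda}$, again by \eqref{eq:Brel}. This proves the claim. Hence $\varsigma(\eta_{g,\Lambda})$ is a multiple of $\eta_{\varsigma(g),\Lambda}$.

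To find the multiple we compute one period. The span of $\Sigma_F$ is the sum of the $\R e_j$, $j\notin U$, and a subspace of $\R^U$ of dimension $\#U-d$. Adjoining roots $v_j=y_j^{1/\#G}$ for $j\notin U$, we obtain a monomial map
$$(\C^*)^{\#U-d}\times(\C^*)^{\Lambda\setminus U}\times\C^{I\setminus\Lambda}\times(\C^*)^{\{1,\dots,N\}\setminus I}\longrightarrow Y'.$$
Take the compact torus in the first two factors, and $\R_{\ge0}$ in each coordinate of the third. In each coordinate of the fourth, take the path on which $y_j$ comes from $+\infty$, circles $0$ once and returns. The image is an integral rapid decay cycle relative to $\partial Y'$, which depends only on $I$ and $\Lambda$.

By the Euler and Hankel integrals for the Gamma function, the period of $\eta_{g,\Lambda}$ over this cycle is
$$\kappa\prod_{j\notin I}\big(e^{2\pi\ii\theta_j(g)}-1\big),$$
where $\kappa\in\Q^\times$ depends only on $I$ and $\Lambda$. This number is nonzero, and $\varsigma$ carries it to the period of $\eta_{\varsigma(g),\Lambda}$. So the multiple is $1$.
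\end{proof}

By Lemma~\ref{lem:positive}, the rule $y^\lambda\mapsto v^{|\lambda|}y^\lambda$ defines a continuous action of the monoid $\R_{\ge0}$ on $Y_F$. The same rule defines rotations by $v=e^{\ii\phi}$, $\phi\in\R$. In both cases $f_0$ is multiplied by $v$.

\begin{proposition}\label{prop:cycle}
There is a linear map $\beta\mapsto\gamma_\beta$ from $\cH$ to rapid decay cycles for $f_0$, which takes $\cH_\Q$ to rational cycles, such that
\begin{equation}\label{eq:period}
(2\pi\ii)^{-d/2}z^{n/2}\big\la P_\theta(t,z),\Phi_\beta(\tau(t),z)\big\ra
=\sum_m\frac{t^m}{m!\,(-z)^{|m|}}\int_{\gamma_\beta^\phi}y^{\theta+m\lambda}e^{-f_0/z}\frac{dy}y
\end{equation}
as formal series in $t$, for all $\theta\in\Theta_F$. Here $\phi=\arg z$, and $\gamma_\beta^\phi$ is the rotation of $\gamma_\beta$ by $\phi$. If $n>0$, then $\gamma_\beta$ is the cone $\R_{\ge0}\cdot\delta_\beta$ over a compact semialgebraic cycle $\delta_\beta$ in $f_0^{-1}(1)$ relative to $\partial Y_F$.
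\end{proposition}
\begin{proof}
Comparing \eqref{eq:relations} with \eqref{eq:Brel}, we see that
$$\ell_\beta(y^\theta)=(2\pi\ii)^{-d/2}\big\la[\theta](1),\widehat\Gamma\beta\big\ra$$
is a well-defined functional on $H$. On $\cH_{g^{-1}}$, the Gamma map is multiplication by $(2\pi\ii)^{N_g/2}\prod_{j\notin I_g}\Gamma(\theta_j(g))$. Using \eqref{eq:degree}, we get
$$\ell_\beta(\eta_{g,\Lambda})=\la\xi_{g,\Lambda},\beta_{g^{-1}}\ra .$$
Both $\xi_{g,\Lambda}$ and the pairing are rational, and depend on $g$ only through $I_g$. For $\beta\in\cH_\Q$, Lemma~\ref{lem:galois} now shows that $\ell_\beta$ commutes with $\operatorname{Aut}(\C)$. So $\ell_\beta$ is given by a rational cycle $\gamma_\beta$.

If $n=0$, then $Y_F$ is a point. If $n>0$, then $|\theta|>0$ on $\Theta_F$, so the action of $\R_{\ge0}$ contracts $Y_F$ into $\partial Y_F$. Hence $H^*(Y_F,\partial Y_F)=0$, and the rapid decay homology is $H_{n-1}(f_0^{-1}(1),f_0^{-1}(1)\cap\partial Y_F)$. The identification is given by taking cones. Choose conical representatives for a basis of $\cH_\Q$ and extend linearly.

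By \eqref{eq:unitary} and the skew-adjointness of $\gr$, we have $\la P_\theta,\Phi_\beta\ra=\la z^{\gr}I_\theta,\widehat\Gamma\beta\ra$. By \eqref{eq:I} and \eqref{eq:homog}, the left side of \eqref{eq:period} is therefore
$$\sum_m\frac{t^m}{m!\,(-z)^{|m|}}\,z^{|\theta+m\lambda|}\,\ell_\beta(y^{\theta+m\lambda}).$$
Here $y^{\lambda_i}=0$ on $Y_F$ if $\lambda_i\notin\Sigma_F$. Rescaling the cycle by $z$ gives the right side.
\end{proof}

\section{Stokes phenomenon}\label{sec:stokes}

\subsection{An estimate for the flat sections}
The series \eqref{eq:period} may diverge if some $|\lambda_i|>1$, so we truncate both sides. Let $\overline\gamma^\phi_\beta$ be the part of $\gamma^\phi_\beta$ where $|f_0|\le1$. For a small constant $\epsilon>0$, let $\overline P_\theta$ be the sum of the terms $t^m$ of $P_\theta$ with $|m|\le\epsilon/|z|$.

\begin{lemma}\label{lem:estimate}
There are $\epsilon>0$ and a ball around $t=0$, independent of $\theta$, $\beta$ and $\phi$, on which the following hold as $z\to0$ with $\arg z=\phi$.
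\begin{enumerate}
\item Each $\overline P_\theta$ is bounded. The matrix formed by the $\overline P_\theta$ for the basis labels has bounded inverse.
\item We have
$$(2\pi\ii)^{-d/2}z^{n/2}\la\overline P_\theta,\Phi_\beta\ra-\int_{\overline\gamma^\phi_\beta}y^\theta e^{-f_t/z}\frac{dy}y=O(e^{-1/3|z|}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Proposition~\ref{prop:convergence}, the coefficient of $t^mz^k$ in $P_\theta$ is bounded by $C_\theta C^{|m|}\rho^{-k}k!$. It vanishes unless $k\le C|m|+C_\theta$, because the same is true of $I_\theta$ and $S$ has no positive powers of $z$. For small $\epsilon$ and $z$, the retained terms satisfy $k|z|\le\rho/2$, so $\rho^{-k}k!\,|z|^k\le2^{-k}$. Thus $\overline P_\theta$ is bounded on a fixed ball $\|t\|\le r_0$, and the matrix is $\mathrm{id}+O(\|t\|)$ uniformly in $z$.

(2) Denote the difference by $\mathsf D(t)$. For fixed $z$ it is holomorphic on $\|t\|\le r_0$. By (1) and \eqref{eq:Sbound}, it is $O(e^{C/|z|})$ there.

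For $|m|\le\epsilon/|z|$, formula \eqref{eq:period} expresses the coefficient of $t^m$ in $\mathsf D$ as an integral over the part of the cone where $|f_0|\ge1$. The functions $y^{\lambda_i}$ are bounded on $\delta_\beta$. So this coefficient is at most
$$C_\theta\frac{(C/|z|)^{|m|}}{m!}\int_1^\infty v^{C|m|+C_\theta}e^{-v/|z|}\,dv\le C_\theta\frac{(C/|z|)^{|m|}}{m!}\,e^{-1/2|z|}.$$
Here we used $v\le e^v$, and took $\epsilon$ and $z$ so small that $C|m|+C_\theta\le1/(2|z|)$.

We sum these terms, and bound the remaining ones by Cauchy's inequality. For $\|t\|\le r_0/2$ this gives
$$\mathsf D(t)=O\Big(e^{(C\|t\|-1/2)/|z|}+e^{C/|z|}\big(\|t\|/r_0\big)^{\epsilon/|z|}\Big).$$
Both terms are $O(e^{-1/3|z|})$ once $\|t\|$ is small enough.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:spectrum}}
By Propositions~\ref{prop:mirror} and~\ref{prop:convergence}, the map $\tau$ is a biholomorphism of germs. For each face datum, extend $y^\theta\mapsto P_\theta$ to a linear map $P$ on $\C[\Theta_F]$. The right side of \eqref{eq:period} is the termwise expansion of $\int y^\theta e^{-f_t/z}dy/y$. Integrating by parts, and differentiating in $z$, we obtain
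\begin{align}
P(y^\theta\,y_j\partial_jf_t)&=z\theta_jP_\theta,\label{eq:P1}\\
P(f_ty^\theta)&=\Big(z^2\partial_z+\mathscr E\star_{\tau(t)}+z\,\gr+\frac{nz}2\Big)P_\theta.\label{eq:P2}
\end{align}
By Proposition~\ref{prop:convergence}, these identities hold in $\cH[[z]]$ for each small $t$.

Set $z=0$. The $P_\theta(t,0)$ span $\cH$, so we get a surjection
$$\bigoplus_{(F,\alpha)}\C[\Theta_F]\Big/\sum_j(y_j\partial_jf_t)\,\C[\Theta_F]\longrightarrow\cH$$
which intertwines $f_t$ with $\mathscr E\star_{\tau(t)}$. The source is a coherent sheaf on $Y$. It is supported where all $y_j\partial_jf_t$ vanish, which is the union of the critical loci of $f_t$ on the torus orbits. So it is annihilated by a polynomial in $f_t$ whose roots are the corresponding critical values. The theorem follows. \qed

\subsection{A proof of Theorem~\ref{thm:main}}
For $v>0$, let $v\cdot\bt$ be obtained by multiplying each component of $\bt$ of complex degree $k$ by $v^{1-k}$. Homogeneity gives
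$$\Phi_\beta(v\cdot\bt,vz)=v^{-\gr}\Phi_\beta(\bt,z).$$
It therefore suffices to treat $\bt=\tau(t)$ with $t$ in a small ball. We then let $\mathcal U$ be the union of all rescalings of the image of this ball.

\smallskip
\emph{Part (1).} By \eqref{eq:P1} and \eqref{eq:P2}, the map $y^\theta\mapsto P_\theta$ is a morphism over $\C((z))$ from $\mathcal G_F(f_t)$, twisted by $z^{-n/2}$, to the dual of the quantum connection. The sum of these morphisms over the face data is surjective. Exponential type and quasi-unipotence pass to quotients and duals. So (1) follows from Proposition~\ref{prop:laplace}.

\smallskip
\emph{Parts (2) and (3).} Choose a generic radius $c\in(1/4,1/2)$. Now let $\bV_\phi$ denote the direct sum, over our face data, of the lattices of Proposition~\ref{prop:laplace} for $f=f_t$.

For small $t$, the function $f_t$ is uniformly close to $f_0$ on all the chains $\overline\gamma^\phi_\beta$. So these chains are relative cycles, and their classes in $\bV_\phi\otimes\C$ are locally constant in $\phi$. We obtain a linear map
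$$\Psi:\cH\longrightarrow\bV_\phi\otimes\C,$$
compatible with parallel transport in $\phi$. By Proposition~\ref{prop:cycle}, it takes $\cH_\Q$ into $\bV_\phi\otimes\Q$. Shrink the ball so that $C\|t\|<1/16$ in \eqref{eq:Sbound}, and so that $|u|<1/16$ for all $u\in\mathfrak E(\bt)$.

The map $\Psi$ is injective. Indeed, suppose $\Psi(\beta)=0$, and take a generic $b\in(1/10,1/8)$. By Proposition~\ref{prop:laplace}, all the integrals in Lemma~\ref{lem:estimate} are $O(e^{-b/|z|})$. The lemma then gives $\Phi_\beta=O(e^{-1/10|z|})$. By \eqref{eq:Sbound}, this forces $\beta=0$.

Now let $\phi$ be admissible. The Stokes decomposition is locally constant in $\phi$, so we may assume that $\phi$ is generic. Let $\beta\in\cA_\phi(u)$ and $\phi'=\phi\pm\pi/2$. By Lemma~\ref{lem:estimate}, the integrals over $\overline\gamma_\beta^{\phi'}$ are $O(e^{-b/|z|})$ along $\arg z=\phi'$, for every $b<\Rea(e^{-\ii\phi'}u)$. By Proposition~\ref{prop:laplace}, $\Psi(\beta)$ can have a nonzero component at $u'$ only if
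$$\Rea\big(e^{-\ii\phi'}(u'-u)\big)\ge0$$
for both choices of $\phi'$. This means that $u'-u$ is a real multiple of $e^{\ii\phi}$, so $u'=u$ by genericity. Thus $\Psi(\cA_\phi(u))\subset\bV_\phi(u)\otimes\C$.

Since $\cH=\bigoplus_u\cA_\phi(u)$ and $\Psi$ is injective, we conclude that
$$\cA_\phi(u)=\Psi^{-1}\big(\bV_\phi(u)\otimes\C\big).$$
This is the preimage of a rational subspace under a rational map, which proves (2).

Finally, put $\cH_\Z=\Psi^{-1}(\bV_\phi)$. It is a lattice of full rank in $\cH_\Q$ and is independent of $\phi$. Let $\beta\in\cH_\Z$ have Stokes components $\beta_u$. Then the $\Psi(\beta_u)$ are the components of $\Psi(\beta)$ in $\bV_\phi=\bigoplus_u\bV_\phi(u)$, so they are integral. Hence $\beta_u\in\cH_\Z$ for all $u$, which proves (3). \qed

\end{document}
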